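\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\id}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\newcommand{\Ent}{\mathop{\rm Ent}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\curl}{\mathop{\rm curl}\nolimits}

\title[Large deviations of the current for asymmetric exclusion]
{Large deviations of the empirical current for asymmetric exclusion
processes in arbitrary dimension}
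\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the asymmetric exclusion process with drift $v$ on the
$d$--dimensional torus of side $N$, and the probability that its
current, averaged over a time $T$, falls below a fixed fraction of the
typical value. We prove that the logarithm of this probability is of
order $-N^d(1+\gamma_NT)$, where $\gamma_N$ is the minimum of
$|k|^2/N^2+|k\cdot v|/N$ over the nonzero integer vectors $k$. For
$d\ge2$ the speed of the large deviations thus depends on the
arithmetic of the drift. In the plane, the cost per unit of time is
bounded for rational slopes and of order $N^{2/3}$ for quadratic
irrational ones. When the asymmetry is along a coordinate axis we
compute the limiting rate function. The proofs are based on the joint
rate function for the empirical measure and flow.
\end{abstract}

\maketitle
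\thispagestyle{empty}

\section{Introduction}

The large deviations of the time averaged current are among the basic
objects of non--equilibrium statistical mechanics. For a finite system
they are described by the so--called \emph{level 2.5} large deviation
principle (LDP) for the empirical measure and the empirical flow, whose
rate function is explicit. Bertini, Faggionato and Gabrielli \cite{BFG}
proved this LDP for Markov chains on countable state spaces. They also
proposed to analyze the current of interacting particle systems by
letting the number of particles diverge in its rate function.

For diffusive systems the expected limit is the functional of the
macroscopic fluctuation theory \cite{BDGJL,BD}. The program has been
carried out in \cite{BGL} for the weakly asymmetric exclusion process
on the torus of side $N$, where the driving field is of order $1/N$.
For a field of order one the theory is essentially one--dimensional.
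Derrida and Lebowitz \cite{DL} computed the rate function of the
totally asymmetric process on a ring by Bethe ansatz, see \cite{LK} for
partial asymmetry. They found that the cost per unit of time of
lowering the current stays bounded as $N\to\infty$. Bodineau and
Derrida \cite{BD} explained this formula by a pair made of a shock and
a non--entropic shock, in agreement with the hydrodynamic large
deviations of Jensen and Varadhan \cite{Je,Va}, which Quastel and Tsai
\cite{QT} completed for the totally asymmetric process.

In dimension $d\ge2$ there is no exact solution. A wall across the
drift lowers the current at a cost of order $N^{d-1}$ per unit of time,
and this is the scale of the multidimensional Jensen--Varadhan
functional studied in \cite{BBC}. On the other hand, the Dirichlet form
only shows that the cost is at least of order $N^{d-2}$. To our
knowledge, the correct order had not been determined.

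The aim of this paper is to determine it for every dimension, every
finite range jump law with nonzero drift $v$, and every time $T\ge1$.
The cost per unit of time turns out to be of order $N^d\gamma_N$, where
\begin{equation}\label{gamma}
 \gamma_N:=\min_{k\in\bb Z^d\setminus\{0\}}
 \Big\{\frac{|k|^2}{N^2}+\frac{|k\cdot v|}{N}\Big\}.
\end{equation}
For $d\ge2$ the wall is therefore never optimal. The cost is of order
$N^{d-2}$ if the components of $v$ satisfy an integer relation, while
it is $N^{d(d-1)/(d+1)+o(1)}$ for almost every $v$. The mechanism is a
separation of the particles into full and empty bands that are almost
parallel to the drift. On the torus the normal to the bands is an
integer vector $k$. The first term in \eqref{gamma} is the price of
opposing the diffusion across the bands, and the second one is the
price of their misalignment. When the asymmetry is along a coordinate
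axis the bands can be exactly aligned. In that case we prove that the
rescaled rate function converges, and we identify the limit.

The main point is to exclude any cheaper mechanism. We show that if the
cost per site and unit of time is $\kappa$, then the density is nearly
constant on tubes of length $o(\kappa^{-1})$ along the drift and width
$o(\kappa^{-1/2})$. These tubes are in general much longer than $N$,
and they cover the torus when $\kappa\ll\gamma_N$. The estimate across
the drift is the usual two blocks estimate. The one along the drift is
a nonlinear effect, and its proof has three ingredients. We first
reroute the asymmetric part of the flow along discrete lines parallel
to $v$, with an error controlled by the level 2.5 functional. We then
derive an entropy balance for the marginals on arbitrary sets of sites.
Finally we apply it to level sets adapted to the density, after
conditioning on a coarse description of the whole trajectory.

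Several ideas are borrowed. The use of time reversal and of the entropy
of marginals comes from \cite{Je,Va}. The control of the asymmetry
along short cycles is the principle behind the sector condition of
\cite{Va95}. The commutator \eqref{comm} is Tartar's \cite{Ta}, and we
use it through an interaction functional as Golse and Perthame
\cite{GP} do for conservation laws. Compensated compactness has been
applied to particle systems with a diverging viscosity, see \cite{FT};
here the dynamics is not modified. Our trial measures are periodic
versions of the blocking measures, for which we refer to \cite{BL}.
Profiles that are constant along the drift appear in the diffusive
hydrodynamic limit of \cite{LSV}, and bands have been found in
\cite{TPGH} as optimal fluctuations of planar weakly asymmetric
systems. For a single random walk on the torus, Chatterjee \cite{Ch}
observed that the relaxation time of time averages depends on the
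arithmetic of the drift; it is of order $1/\gamma_N$.

We finally mention what is left open. For a general drift we obtain the
order of the cost and not its precise asymptotics. For rational
directions that are not coordinate axes we expect a formula as in
Theorem~\ref{t:axis}, with a Green--Kubo diffusion matrix, but we do
not prove it.

\section{Notation and results}\label{s:res}

Fix $d\ge1$, jump rates $p\colon\bb Z^d\setminus\{0\}\to\bb R_+$ and a
sequence of integers $K_N$. Our assumptions are the following:
\begin{itemize}
\item[(A1)] the support of $p$ is finite and generates $\bb Z^d$ as a
group;
\item[(A2)] the drift $v:=\sum_z z\,p(z)$ is not zero;
\item[(A3)] $K_N/N^d\to m\in(0,1)$.
\end{itemize}
We label the coordinates so that $v_1\ne0$. Let
$\Lambda:=\bb Z^d/N\bb Z^d$, with $N$ large, and let $\Omega$ be the set
of the $\eta\in\{0,1\}^\Lambda$ with $K_N$ particles. We write
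$\eta^{xy}$ for the configuration in which $\eta_x$ and $\eta_y$ are
exchanged, and
\[
 \nabla_{xy}\Psi(\eta):=\Psi(\eta^{xy})-\Psi(\eta),\qquad
 \iota_{xy}(\eta):=\eta_x(1-\eta_y),\qquad \chi(u):=u(1-u).
\]
The \emph{exclusion process} jumps from $\eta$ to $\eta^{xy}$ at rate
$p(y-x)\iota_{xy}(\eta)$. It is irreducible, and the uniform
probability $\pi$ on $\Omega$ is invariant. Its law with initial
distribution $\mu$ is denoted by $\bb P_\mu$. Constants $C,c>0$ may
change from line to line and never depend on $N$ or $T$. We write
$a_N\asymp b_N$ if $ca_N\le b_N\le Ca_N$ for large $N$.

\subsection{Empirical flow and empirical current}

A \emph{flow} is a family of numbers $Q_{xy}(\eta)\ge0$ that vanish
unless $p(y-x)\iota_{xy}(\eta)>0$. We denote by $\|Q\|$ its $\ell^1$
norm and set
\[
 Q(\nabla\Psi):=\sum_{x,y,\eta}Q_{xy}(\eta)\nabla_{xy}\Psi(\eta),\qquad
 J(Q):=\frac1{N^d}\sum_{x,y,\eta}(y-x)\,Q_{xy}(\eta).
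\]
We write $\div Q=0$ if $Q(\nabla\Psi)=0$ for every $\Psi$. Given a
probability $\mu$ on $\Omega$, let
$Q^\mu_{xy}(\eta):=p(y-x)\iota_{xy}(\eta)\mu(\eta)$ and
\begin{equation}\label{I}
 I(\mu,Q):=\sum_{x,y,\eta}\Phi\big(Q_{xy}(\eta),Q^\mu_{xy}(\eta)\big),
 \qquad \Phi(q,b):=\sup_{s\in\bb R}\{qs-b(e^s-1)\}.
\end{equation}
Thus $\Phi(q,b)=q\log(q/b)-q+b$ for $q,b>0$, and $I$ is jointly convex.
The empirical flow $\mc Q_T$ counts the transitions in $[0,T]$ per unit
of time, and $J_T:=J(\mc Q_T)$ is the \emph{empirical current}. Its
typical value is $J(Q^\pi)=\chi(m)v+o(1)$.

By \cite{BFG}, as $T\to\infty$ the empirical measure and flow satisfy a
LDP whose rate function is $I$ if $\div Q=0$ and $+\infty$ otherwise.
Hence, for $\theta>0$,
\begin{equation}\label{IN}
 \begin{split}
 \mc I_N(\theta)&:=-\lim_{T\to\infty}\frac1T
 \log\bb P_\pi\big(J_T\cdot v\le\theta|v|^2\big)\\
 &\;=\min\big\{I(\mu,Q):\ \div Q=0,\ J(Q)\cdot v\le\theta|v|^2\big\}.
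 \end{split}
\end{equation}
Here we used that the last expression is finite and convex in $\theta$,
and therefore continuous on $(0,\infty)$.

\subsection{Speed of the large deviations}

Recall \eqref{gamma}, and note that $N^{-2}\le\gamma_N\le C/N$. Our
first main result is the following.

\begin{theorem}\label{t:speed}
Assume (A1)--(A3) and let $0<\theta<\chi(m)$. There are constants
$c,C>0$ such that, for all large $N$ and all $T\ge1$,
\begin{align}
 \bb P_\pi\big(J_T\cdot v\le\theta|v|^2\big)
 &\le\exp\big\{-c\,N^d(1+\gamma_NT)\big\},\label{ub}\\
 \bb P_\pi\big(J_T\cdot v\le\theta|v|^2\big)
 &\ge\exp\big\{-C\,N^d(1+\gamma_NT)\big\}.\label{lb}
\end{align}
In particular, $\mc I_N(\theta)\asymp N^d\gamma_N$.
\end{theorem}

Since $\pi(\eta)\ge2^{-N^d}$, the bound \eqref{ub} holds from every
initial configuration, with a smaller $c$, as soon as $\gamma_NT$ is
large enough.

\begin{corollary}\label{t:exp}
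Let $0<\theta<\chi(m)$ and $\alpha_d:=d(d-1)/(d+1)$.
\begin{itemize}
\item[(i)] For every drift, $cN^{d-2}\le\mc I_N(\theta)\le CN^{\alpha_d}$.
\item[(ii)] If $k\cdot v=0$ for some $k\in\bb Z^d\setminus\{0\}$, then
$\mc I_N(\theta)\asymp N^{d-2}$.
\item[(iii)] If $\inf_{k\ne0}|k|^{d-1}|k\cdot v|>0$, then
$\mc I_N(\theta)\asymp N^{\alpha_d}$.
\item[(iv)] For Lebesgue almost every drift,
$\mc I_N(\theta)=N^{\alpha_d+o(1)}$.
\end{itemize}
\end{corollary}

\subsection{Rate function for a drift along an axis}

\begin{condition}\label{c:axis}
The dimension is $d\ge2$, and $p(z)=p(-z)$ for every
$z\notin\bb Ze_1$.
\end{condition}

Let $\ms S:=\frac12\sum_zp(z)\,z\otimes z$. For a profile
$\rho\colon\bb T^d\to[0,1]$ on the unit torus, set
\[
 \mc W(\rho):=\sup_G\int_{\bb T^d}
 \big[\rho\,\div(\ms SG)-\chi(\rho)\,G\cdot\ms SG\big]
 =\int_{\bb T^d}\frac{\nabla\rho\cdot\ms S\nabla\rho}{4\chi(\rho)},
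\]
where $G$ runs over the smooth vector fields. This functional is
convex, and it is infinite outside $H^1(\bb T^d)$. For $\theta>0$ let
\begin{equation}\label{F}
 \mc F(\theta):=\inf\Big\{\mc W(\rho):\ \partial_1\rho=0,\
 \int\rho=m,\ \int\chi(\rho)\le\theta\Big\}<+\infty .
\end{equation}

\begin{theorem}\label{t:axis}
Assume (A1)--(A3) and Condition~\ref{c:axis}. For every $\theta>0$,
\[
 \lim_{N\to\infty}N^{2-d}\,\mc I_N(\theta)=\mc I(\theta),
\]
where $\mc I$ is the largest convex function on $(0,\infty)$ that lies
below $\mc F$.
\end{theorem}

\begin{remark}\label{r:corner}
Let $s_0$ be the minimum of $k\cdot\ms Sk$ over the nonzero
$k\in\bb Z^d$ with $k_1=0$. From $4\chi\le1$ and the Poincar\'e
inequality we get $\mc I(\theta)\ge4\pi^2s_0(\chi(m)-\theta)$, while
$\mc I=0$ on $[\chi(m),\infty)$. Thus $\mc I$ has a corner at the
typical current. For $m=1/2$, sinusoidal profiles of small amplitude
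show that the slope $4\pi^2s_0$ is exact.
\end{remark}

\subsection{Outline}
Sections \ref{s:est} and \ref{s:geo} contain entropy estimates and the
rerouting of the flow. In Section~\ref{s:drift} we prove that the
density is nearly constant along the drift. Theorems \ref{t:speed} and
\ref{t:axis} are proved in Sections \ref{s:speed} and \ref{s:axis}.
Section~\ref{s:ex} contains the proof of Corollary~\ref{t:exp} and some
planar examples. Two elementary inequalities are left to the appendix.

\section{Entropy estimates}\label{s:est}

\subsection{Flows associated to a path law}

We shall use the bounds
\begin{equation}\label{young}
 |(q-b)s|\le\Phi(q,b)+2b(\cosh s-1),\qquad
 (\sqrt q-\sqrt b)^2\le\Phi(q,b).
\end{equation}
Optimizing the first one over $s\in(0,1]$ we get, with $I=I(\mu,Q)$,
\begin{equation}\label{l1}
 \|Q-Q^\mu\|\le C\big(I+\sqrt{N^dI}\,\big).
\end{equation}
Let $I^*(\mu,Q)$ be defined as in \eqref{I} with $Q^\mu_{xy}(\eta)$
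replaced by $p(y-x)\iota_{xy}(\eta)\mu(\eta^{xy})$. This is the cost of
the reversed flow for the adjoint dynamics.

Let $P$ be a probability on $D([0,T];\Omega)$ with one--time marginals
$\mu_t$, and assume that $\mc H(P):=\Ent(P|\bb P_{\mu_0})$ is finite.
By Girsanov's theorem \cite{Le}, under $P$ the jumps from $x$ to $y$
have predictable intensities $\lambda_{xy}(t)$, and $\mc H(P)$ is the
expectation of
$\int_0^T\sum_{x,y}\Phi\big(\lambda_{xy}(t),p(y-x)\iota_{xy}(\eta(t))\big)dt$.
Set $Q_{t,xy}(\eta):=E_P[\lambda_{xy}(t)\id_{\eta(t-)=\eta}]$. Then
$\int_0^TQ_t\,dt=T\,E_P[\mc Q_T]$ and, by Jensen's inequality,
\begin{equation}\label{cont}
 \frac{d}{dt}\mu_t(\Psi)=Q_t(\nabla\Psi),\qquad
 \int_0^TI(\mu_t,Q_t)\,dt\le\mc H(P).
\end{equation}
Both relations persist if $(\mu_t,Q_t)$ is replaced by
$(1-\epsilon)(\mu_t,Q_t)+\epsilon(\pi,Q^\pi)$. The estimates below are
uniform in $\epsilon$, which can be taken arbitrarily small. We
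therefore assume that $\mu_t$ is bounded away from zero on $\Omega$.

Since $\sum_{x,y}p(y-x)(\eta_x-\eta_y)=0$, we have
$I-I^*=Q_t(\nabla\log\mu_t)=\frac d{dt}\Ent(\mu_t|\pi)$. Hence
\begin{equation}\label{back}
 \int_0^TI^*(\mu_t,Q_t)\,dt\le\mc H(P)+N^d\log2 .
\end{equation}

\subsection{Approximate exchangeability}

Set
\[
 D_{xy}=D_{xy}(\mu):=\sum_\eta
 \big(\sqrt{\mu(\eta)}-\sqrt{\mu(\eta^{xy})}\big)^2 .
\]
This is a convex function of $\mu$, and
$\sum_\eta|\mu(\eta)-\mu(\eta^{xy})|\le2\sqrt{D_{xy}}$. For a
self--avoiding path $x=x_0,\dots,x_k=y$, the exchange of $x$ and $y$ is
a product of $2k-1$ exchanges along the path, so that
$\sqrt{D_{xy}}\le2\sum_i\sqrt{D_{x_{i-1}x_i}}$. When $p(y-x)>0$, by
\eqref{young} $D_{xy}$ is bounded by a constant times the terms of
$I+I^*$ with indices $x,y$. In view of (A1), for every $r$ we get
\begin{equation}\label{dir}
 \sum_{|x-y|\le r}D_{xy}(\mu)\le C_r\big(I(\mu,Q)+I^*(\mu,Q)\big).
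\end{equation}

For a translation invariant law $P$, let
$\bar\mu:=T^{-1}\int_0^T\mu_t\,dt$. If $\mc H(P)\le\kappa N^dT$ with
$\kappa\le1$, then \eqref{l1}, \eqref{cont} and convexity give
\begin{equation}\label{cur}
 E_P[J_T]=\sum_zz\,p(z)\,\bar\mu(\iota_{0z})+O(\sqrt\kappa).
\end{equation}
We say that $P$ \emph{has cost} $\kappa\in(0,1]$ if it is translation
invariant, $T\ge1/\kappa$, and $\mc H(P)\le\kappa N^dT$. We then define
an even function on $\Lambda$ by $\Delta(0):=0$ and
\[
 \Delta(y):=\bar\mu(\eta_0\eta_{e_1})-\bar\mu(\eta_0\eta_y),
 \qquad y\ne0 .
\]
For $B\subset\Lambda$, let $u_B$ be the mean of $\eta$ over $B$.

\begin{lemma}\label{t:iso}
If $P$ has cost $\kappa$, then $D_{xy}(\bar\mu)\le C\kappa|x-y|^2$ and
\begin{equation}\label{lip}
 |\Delta(y)-\Delta(y')|\le C\sqrt\kappa\,|y-y'| .
\end{equation}
If $B,B'$ have diameter at most $L$ and contain at least $k$ sites,
then for $x\in B$ and $x'\in B'$
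\begin{equation}\label{blocks}
 \begin{split}
 \bar\mu(u_B^2)&=\bar\mu(\eta_0\eta_{e_1})+O(L\sqrt\kappa+1/k),\\
 \bar\mu\big((u_B-u_{B'})^2\big)&=2\Delta(x'-x)+O(L\sqrt\kappa+1/k).
 \end{split}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cont}--\eqref{dir}, convexity and translation invariance,
$D_{xy}(\bar\mu)\le C\kappa$ for nearest neighbors. The first claim
follows by using a shortest path. For $y,y'\ne0$, exchanging $y$ and
$y'$ gives \eqref{lip}. The remaining case follows from
$\Delta(0)=\Delta(e_1)$. To get \eqref{blocks}, expand the squares.
Pairs of equal sites contribute $O(1/k)$, and \eqref{lip} applies to
all the others.
\end{proof}

\subsection{Local equilibrium}

The next lemma is a one block estimate in which we may condition on an
arbitrary set of sites.

\begin{lemma}\label{t:le}
Let $\mu$ be a probability on $\Omega$ and let $A,B\subset\Lambda$ be
such that $|B\cap A|\ge k$ and $|B\setminus A|\ge k$. For distinct
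$x,y\in B\setminus A$,
\[
 \mu\big(\big|\mu[\eta_x|\eta_A]-u_B\big|\big)
 +\mu\big(\big|\mu[\iota_{xy}|\eta_A]-\chi(u_B)\big|\big)
 \le \frac C{\sqrt k}+C|B|\sqrt{D_B},
\]
where $D_B:=\sum_{z,z'\in B}D_{zz'}(\mu)$.
\end{lemma}

\begin{proof}
Let $\nu$ be the average of $\mu$ over the permutations of $B$. Each of
them is a product of at most $|B|$ exchanges, so
$\sum_\eta|\mu(\eta)-\nu(\eta)|\le2|B|\sqrt{D_B}$. Set
$u':=u_{B\cap A}$ and $u'':=u_{B\setminus A}$. By exchangeability, both
are within $C/\sqrt k$ of $u_B$ in $L^1(\nu)$. Moreover, if $|G|\le1$
depends only on $\eta_A$, then
\[
 \nu(G\eta_x)=\nu(Gu''),\qquad
 \nu(G\iota_{xy})=\nu\big(G\chi(u'')\big)+O(1/k).
\]
Thus $\mu\big(G(\eta_x-u')\big)$ and
$\mu\big(G(\iota_{xy}-\chi(u'))\big)$ are bounded by the right hand
side of the statement, and so is $\mu(|u'-u_B|)$. As $u'$ depends only
on $\eta_A$, we conclude by taking the supremum over $G$.
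\end{proof}

\section{Structure of the flows of small cost}\label{s:geo}

\subsection{Rerouting}

Let $\omega$ be an antisymmetric function on $\Lambda\times\Lambda$. We
set $\omega_j:=\sum_x\omega(x,x+e_j)$ and
$\curl\omega(x,y,z):=\omega(x,y)+\omega(y,z)+\omega(z,x)$. We write
$X\equiv X'$ if $|X-X'|\le C\sum|\curl\omega(x,y,z)|$, where the sum is
over the triples of diameter at most $r$, with $C$ and $r$ independent
of $N$ and $\omega$.

\begin{lemma}\label{t:route}
Let $v'\in\bb R^d$, and let $\Pi\colon\bb R^d\to\bb Z^d$ be a
measurable map commuting with the translations by $N\bb Z^d$. Assume
that $|v'|$ and $\sup_\xi|\Pi\xi-\xi|$ are bounded uniformly in $N$.
Then
\[
 \sum_{x,y}p(y-x)\,\omega(x,y)\equiv\sum_jv_j\omega_j,\qquad
 \int_{[0,N)^d}\omega\big(\Pi\xi,\Pi(\xi+v')\big)\,d\xi
 \equiv\sum_jv'_j\omega_j .
\]
\end{lemma}

\begin{proof}
For bounded $z,z'$ we have
$\sum_x\omega(x,x+z+z')\equiv\sum_x\omega(x,x+z)+\sum_x\omega(x,x+z')$.
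Hence $\sum_x\omega(x,x+z)\equiv\sum_jz_j\omega_j$, which gives the
first claim. It also gives the second one for the componentwise integer
part $\Pi_0\xi=\lfloor\xi\rfloor$, because $\lfloor\xi+v'\rfloor$ has
mean $v'$ when $\xi$ is uniform in $[0,1)^d$.

For a general $\Pi$, consider the quadrilateral with vertices $\Pi\xi$,
$\Pi(\xi+v')$, $\Pi_0(\xi+v')$, $\Pi_0\xi$. The circulation of $\omega$
around it is a sum of two curls. Integrate it over $\xi$. The two sides
joining a value of $\Pi$ to a value of $\Pi_0$ cancel by translation
invariance of the Lebesgue measure. Each triple occurs for a set of
$\xi$ of bounded measure, and the claim follows.
\end{proof}

We apply the lemma to functions of the form
\begin{equation}\label{omega}
 \omega_\Psi(x,y):=\sum_\eta a_{xy}(\eta)\,\iota_{xy}(\eta)\,
 \nabla_{xy}\Psi(\eta),
\end{equation}
with weights such that $a_{xy}(\eta)=a_{yx}(\eta)=a_{xy}(\eta^{xy})$.
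This makes $\omega_\Psi$ antisymmetric. Given three distinct sites
$\triangle=\{x,y,z\}$, let $a_\triangle(\eta)$ be the minimum of $\mu$
over the configurations obtained from $\eta$ by permuting them. The
exclusion process that moves particles around $\triangle$ in one
direction preserves $a_\triangle$. So the curl vanishes if all three
weights equal $a_\triangle$, and in general
\begin{equation}\label{curl}
 |\curl\omega_\Psi(x,y,z)|\le\sum_{\{x',y'\}\subset\triangle}\ \sum_\eta
 |a_{x'y'}-a_\triangle|\,|\nabla_{x'y'}\Psi| .
\end{equation}

\subsection{Lanes}

Write $x=(x_1,x^\perp)$ and let
$\beta:=N^{-1}\lfloor Nv^\perp/v_1\rfloor$. Since
$N\beta\in\bb Z^{d-1}$, the formula
\[
 \sigma x:=\big(x_1+1,\ x^\perp+\lfloor\beta(x_1+1)\rfloor
 -\lfloor\beta x_1\rfloor\big)
\]
defines a permutation of $\Lambda$, whose orbits we call \emph{lanes}.
It commutes with the translations in the directions $e_2,\dots,e_d$,
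and $\sigma^nx=x+n(1,\beta)+O(1)$ uniformly in $n$ and $x$. The map
\[
 \Pi\xi:=\big(\lfloor\xi_1\rfloor,\
 \lfloor\xi^\perp-\beta\xi_1\rfloor+\lfloor\beta\lfloor\xi_1\rfloor\rfloor\big)
\]
sends the Lebesgue measure to the counting measure and satisfies
$\Pi(\xi+(1,\beta))=\sigma\Pi\xi$. Lemma~\ref{t:route} thus gives
\begin{equation}\label{lanes}
 \sum_{x,y}p(y-x)\omega(x,y)\equiv v_1\sum_x\omega(x,\sigma x)
 +\sum_{j\ge2}(v_j-v_1\beta_j)\,\omega_j ,
\end{equation}
where $|v_j-v_1\beta_j|\le C/N$.

In the rest of this section and in Section~\ref{s:drift}, we consider a
pair $(\mu,Q)$ with $\mu>0$ and $I,I^*$ finite, and we choose in
\eqref{omega}
\[
 a_{xy}(\eta):=\min\{\mu(\eta),\mu(\eta^{xy})\}.
\]
We also set
$\Theta_{xy}(\Psi):=\sum_\eta a_{xy}\,(\cosh\nabla_{xy}\Psi-1)$, and we
fix $r$ large enough.

\begin{lemma}\label{t:weak}
There are numbers $\mf e_{xy}\ge D_{xy}$, $|x-y|\le r$, whose sum
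$\mf e$ is at most $C(I+I^*+N^{d-2})$, with the following property. For
every $\Psi$ and every choice of $\lambda_{xy}=\lambda_{yx}>0$,
\[
 \Big|Q(\nabla\Psi)-v_1\sum_x\omega_\Psi(x,\sigma x)\Big|
 \le\sum_{|x-y|\le r}
 \frac{\mf e_{xy}+C\,\Theta_{xy}(\lambda_{xy}\Psi)}{\lambda_{xy}} .
\]
\end{lemma}

\begin{proof}
Let $b:=p(y-x)\iota_{xy}a_{xy}$. The number $\Phi(Q_{xy}(\eta),b(\eta))$
equals the corresponding term of either $I$ or $I^*$. Use \eqref{young}
with $s=\lambda_{xy}\nabla_{xy}\Psi$. It shows that $Q(\nabla\Psi)$
differs from $\sum_{x,y}p(y-x)\omega_\Psi(x,y)$ by an error of the
stated form.

It remains to bound the curls and the last term in \eqref{lanes}. For
any function $f$ with $0\le f\le a_{xy}$ and any $\lambda>0$,
\[
 \sum_\eta f\,|\nabla_{xy}\Psi|\le\frac1\lambda
 \Big(\sum_\eta\frac{f^2}{a_{xy}}+\Theta_{xy}(\lambda\Psi)\Big).
\]
For the last term of \eqref{lanes} we take $f=a_{xy}/N$, and the sum in
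parentheses is at most $N^{-2}$. For \eqref{curl} we take
$f=a_{xy}-a_\triangle$. Then
$f^2/a_{xy}\le4(\sqrt\mu-\sqrt{a_\triangle})^2$, whose sum over $\eta$
is at most $4(D_{xy}+D_{yz}+D_{zx})$. We conclude by \eqref{dir}.
\end{proof}

\subsection{Entropy flux through a set}

For $A\subset\Lambda$, let $\mu_A$ be the marginal of $\mu$ on
$\{0,1\}^A$, and set $\Psi_A(\eta):=\log\mu_A(\eta_A)$ and
$H_A(\mu):=\mu(\Psi_A)$. Let also $\rho(x):=\mu(\eta_x)$ and
\[
 h(u):=u\log u+(1-u)\log(1-u),\qquad g(u):=\chi(u)h'(u)-u .
\]
Both functions extend continuously to $[0,1]$.

Suppose that exactly one of the sites $x,y$ is in $A$. Call it $x_0$,
and let $A':=A\setminus\{x_0\}$. We introduce the functions of
$\eta_{A'}$
\[
 \mf p:=\mu[\eta_{x_0}|\eta_{A'}],\qquad
 \mf b:=\mu\big[\iota_{xy}\,a_{xy}/\mu\,\big|\,\eta_{A'}\big].
\]
The definition of $a_{xy}$ implies
\begin{equation}\label{bp}
 0\le\mf b\le\min\{\mf p,1-\mf p\},\qquad
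 \mu\big(\big|\mf b-\mu[\iota_{xy}|\eta_{A'}]\big|\big)\le2\sqrt{D_{xy}}.
\end{equation}
On the triangle described by the first two inequalities,
$\mf b\,h'(\mf p)$ is a continuous function of $(\mf b,\mf p)$, with
value zero where $\mf b=0$. When $y=\sigma x$ we set
\[
 g^A_x:=\mu\big(\mf b\,h'(\mf p)\big)-\rho(x_0),
\]
which is bounded by a universal constant.

\begin{lemma}\label{t:flux}
For every $A\subset\Lambda$ and $0<\lambda\le1/2$,
\begin{multline*}
 \Big|Q(\nabla\Psi_A)-v_1\sum_x\big(\id_A(\sigma x)-\id_A(x)\big)g^A_x\Big|\\
 \le C\mf e+C\sum_{|x-y|\le r}|\id_A(x)-\id_A(y)|
 \Big(\frac{\mf e_{xy}}\lambda+\lambda\Big).
\end{multline*}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{t:weak} to $\Psi_A$ and distinguish three kinds of
pairs. If $x,y\notin A$, then $\nabla_{xy}\Psi_A=0$ and we take
$\lambda_{xy}=1$.

If $x,y\in A$ we take $\lambda_{xy}=1/2$. Given $\zeta\in\{0,1\}^A$,
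let $\alpha:=\mu_A(\zeta)$ and $\alpha':=\mu_A(\zeta^{xy})$. The sum of
$a_{xy}$ over $\{\eta_A=\zeta\}$ is at most $\alpha\wedge\alpha'$, and
\[
 (\alpha\wedge\alpha')
 \Big(\cosh\big(\tfrac12\log\tfrac{\alpha'}\alpha\big)-1\Big)
 \le(\sqrt\alpha-\sqrt{\alpha'})^2 .
\]
Hence $\Theta_{xy}(\Psi_A/2)\le D_{xy}(\mu_A)\le D_{xy}(\mu)$. Moreover,
summing Lemma~\ref{t:a1} over the $\zeta$ with $\iota_{xy}(\zeta)=1$,
\begin{equation}\label{inner}
 \big|\omega_{\Psi_A}(x,y)-\big(\rho(y)-\rho(x)\big)\big|\le CD_{xy}.
\end{equation}

If exactly one of $x,y$ is in $A$ we take $\lambda_{xy}=\lambda$. On
$\{\iota_{xy}=1\}$ we have
$\nabla_{xy}\Psi_A=(\id_A(y)-\id_A(x))\,h'(\mf p)$. Therefore
\[
 \omega_{\Psi_A}(x,y)=\big(\id_A(y)-\id_A(x)\big)\,
 \mu\big(\mf b\,h'(\mf p)\big).
\]
Since $\mf b\le e^{-|h'(\mf p)|}$ and $\lambda\le1/2$, we also get
\[
 \Theta_{xy}(\lambda\Psi_A)
 =2\mu\big(\mf b\,[\cosh(\lambda h'(\mf p))-1]\big)\le C\lambda^2 .
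\]

Finally, the differences $\rho(\sigma x)-\rho(x)$ in \eqref{inner}
telescope along each maximal piece of lane contained in $A$. They leave
the value of $\rho$ at the last site minus its value at the first one.
These are the terms $\rho(x_0)$ in the definition of $g^A_x$.
\end{proof}

\section{Correlations along the drift}\label{s:drift}

The next result improves \eqref{lip} in the direction of $v$, from
distances $o(\kappa^{-1/2})$ to distances $o(\kappa^{-1})$.

\begin{proposition}\label{t:drift}
Let $\kappa=\kappa_N\to0$ with $\kappa\ge N^{-2}$, and for each $N$ let
$P$ be a law of cost $\kappa$. If $y=y_N\in\bb Z^d$ satisfies
\[
 \kappa\,|y|+\sqrt\kappa\,\dist(y,\bb Rv)\to0,
\]
then $\Delta(y)\to0$.
\end{proposition}

\begin{proof}
As $\Delta$ is even, we can assume $n:=y_1\ge0$. We have $n\kappa\to0$
and
\[
 |y-\sigma^n0|\le C\big(1+n/N+\dist(y,\bb Rv)\big).
\]
Since $\sqrt\kappa\,n/N\le n\kappa$, by \eqref{lip} it is enough to
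prove that $\Delta(\sigma^n0)\to0$, and we can assume $n\ge1$.

Fix a large integer $\ell$ and a small $\delta>0$. Below $o(1)$ refers
to $N\to\infty$ with $\ell,\delta$ fixed, and constants depend on
$\ell,\delta$ only when indicated. The bracket $\langle\cdot\rangle$
denotes the average over $(t,x)\in[0,T]\times\Lambda$. The symbol
$\varpi$ denotes an increasing concave function with $\varpi(0+)=0$,
independent of $N,\ell,\delta$, that may change from line to line.

\smallskip\noindent
\emph{Step 1. Conditioning on a coarse trajectory.}
Partition $\Lambda$ into small boxes with sides in $[\ell,2\ell]$. Let
$B(x)$ be the one containing $x$, and let
$u(t,x):=u_{B(x)}(\eta(t))$. Set $w:=\lceil\delta\kappa^{-1/2}\rceil$,
so that $w\to\infty$ and $w\le N$. Partition $\Lambda$ also into large
boxes with sides in $[w,2w]$, and $[0,T]$ into intervals with lengths
in $[\delta w,2\delta w]$. Let $U(t,x)$ be the density in the large box
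containing $x$ at the beginning of the interval containing $t$, rounded
down to a multiple of $\delta$.

By \eqref{lip} and \eqref{blocks}, the densities of two boxes, small or
large, at distance at most $Cw$ differ by at most
$C(\ell^{-1/2}+\sqrt\delta)+o(1)$ in $L^1(\bar\mu)$. By \eqref{l1} and
translation invariance, the expected number of jumps along a given bond
in $[0,T]$ is at most $CT$. The ratio between boundary and volume of a
large box is at most $C/w$. So, on average over the time intervals, the
density of a large box changes in each of them by at most $C\delta$.

Let $P^U$ be the law $P$ conditioned on the field $U$, and let
$Y:=\{0\}\times\{0,\dots,w-1\}^{d-1}$. Define
\[
 d_U:=\big\langle E_{P^U}|u-U|\big\rangle
 +\big\langle|U\circ\sigma-U|\big\rangle
 +\frac1{|Y|}\sum_{z\in Y}\big\langle|U(\cdot,\cdot+z)-U|\big\rangle .
\]
The previous bounds give
\begin{equation}\label{dU}
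 E_P[d_U]\le C(\ell^{-1/2}+\sqrt\delta)+o(1).
\end{equation}

The logarithm of the number of possible fields $U$ is at most
\[
 \frac{N^dT}{\delta w^{d+1}}\log(1+1/\delta)\le C_\delta\,\kappa N^dT .
\]
We have $\mc H(P^U)\le\Ent(P^U|\bb P_{\mu_0})$, and the mean of the
latter is $\mc H(P)$ plus the Shannon entropy of $U$. Therefore
\begin{equation}\label{kU}
 \kappa_U:=\kappa+\frac{\mc H(P^U)}{N^dT}\qquad\text{satisfies}\qquad
 E_P[\kappa_U]\le C_\delta\,\kappa .
\end{equation}

In Steps 2 and 3 we fix $U$, and $(\mu_t,Q_t)$ is associated to $P^U$.
All the fields introduced there are thus deterministic. By
\eqref{cont}, \eqref{back} and $\max\{1/T,N^{-2}\}\le\kappa$,
\begin{equation}\label{etot}
 \int_0^T\mf e(t)\,dt\le C\kappa_UN^dT .
\end{equation}

\smallskip\noindent
\emph{Step 2. A weighted entropy.}
We let $\sigma$ act on functions on $\Lambda$ by composition, and we
denote by $\ms M$ the average of the translations by $z\in Y$. Define
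\[
 \ms K:=\ms M\Big(\sum_{i=1}^n\sigma^{-i}-\sum_{i=0}^{n-1}\sigma^i\Big),
 \qquad \ms L:=2-\sigma^n-\sigma^{-n}.
\]
These operators and their adjoints in $\ell^2(\Lambda)$ commute, and
\begin{equation}\label{KL}
 (\sigma-1)\ms K=\ms M\ms L,\qquad
 (\sigma-1)\ms K^*=-\sigma\ms M^*\ms L .
\end{equation}
Let $|f|\le1$. The functions $\ms Kf$ and $\ms K^*f$ change by at most
$4$ under $\sigma$, and by at most $4n/w$ under a unit translation
orthogonal to $e_1$. Hence their increments between sites at distance
at most $r$ are bounded by
\[
 L:=C(1+n/w).
\]

Let $\rho_t(x):=\mu_t(\eta_x)$ and $\varphi_t:=n+\ms K\rho_t\in[0,2n]$.
We consider
\[
 \mc S(t):=\int_0^{2n}H_{A_{t,a}}(\mu_t)\,da,\qquad
 A_{t,a}:=\{x:\varphi_t(x)>a\}.
\]
It satisfies $|\mc S|\le CnN^d$. At each time, order the sites by
decreasing values of $\varphi_t$, breaking ties by a fixed rule. Let
$A(x)$ be the set of sites preceding $x$, and
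\[
 s_t(x):=H_{A(x)\cup\{x\}}(\mu_t)-H_{A(x)}(\mu_t)
 =\mu_t\big(h(\mu_t[\eta_x|\eta_{A(x)}])\big)\in[-\log2,0].
\]
Summing by parts, $\mc S(t)=\sum_x\varphi_t(x)s_t(x)$.

The function $\mc S$ is absolutely continuous, being a Lipschitz
function of $\varphi_t$ and of the $H_A(\mu_t)$. On the set of times at
which a given order is in force, it coincides with the absolutely
continuous function obtained by freezing that order. Hence, by
\eqref{cont}, for almost every $t$
\begin{equation}\label{dS}
 \mc S'=\sum_x\dot\rho(x)\,\ms K^*s(x)
 +\int_0^{2n}Q(\nabla\Psi_{A_{t,a}})\,da .
\end{equation}

The first term is $Q(\nabla\Psi)$ for
$\Psi(\eta)=\sum_x\eta_x\ms K^*s(x)$. We apply Lemma~\ref{t:weak} with
$\lambda_{xy}=\sqrt\kappa/L$, so that
$\Theta_{xy}(\lambda_{xy}\Psi)\le C\kappa$. Setting
$j(x):=\sum_\eta a_{x,\sigma x}\,\iota_{x,\sigma x}\in[0,1]$ and using
\eqref{KL}, this term equals
\[
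 -v_1\sum_xj(x)\,\sigma\ms M^*\ms Ls(x)
 +O\Big(L\big(\mf e/\sqrt\kappa+\sqrt\kappa N^d\big)\Big).
\]
For the second term we use Lemma~\ref{t:flux} with
$\lambda=\sqrt\kappa$. Let $q(x)$ be the average of $g_x^{A_{t,a}}$
over the levels $a$ between $\varphi(x)$ and $\varphi(\sigma x)$. If
these two values are equal, set $q(x):=\mu(g(u_{B(x)}))$. As
$\int|\id_{A_{t,a}}(x)-\id_{A_{t,a}}(y)|\,da=|\varphi(x)-\varphi(y)|\le L$,
the second term equals
\[
 v_1\sum_xq(x)\,\ms M\ms L\rho(x)
 +O\Big(n\mf e+L\big(\mf e/\sqrt\kappa+\sqrt\kappa N^d\big)\Big).
\]
Integrate \eqref{dS} over $[0,T]$ and divide by $N^dT$. By
\eqref{etot}, $T\ge1/\kappa$ and $w\ge\delta\kappa^{-1/2}$, we obtain
\begin{equation}\label{inter}
 \big|\big\langle q\,\ms M\ms L\rho-j\,\sigma\ms M^*\ms Ls\big\rangle\big|
 \le C\Big(\frac{n\kappa}\delta+\sqrt\kappa\Big)\frac{\kappa_U}\kappa .
\end{equation}

\smallskip\noindent
\emph{Step 3. Identification of the fields.}
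Let $k:=\lfloor\sqrt\ell\rfloor$. We call $x$ \emph{good} at time $t$
if $\sigma x\in B(x)$ and both $x$ and $\sigma x$ have at least $k$
predecessors and $k$ successors in $B(x)$. Whatever the order is, the
fraction of sites that are not good is at most $C\ell^{-1/2}$.

If $x$ is good, Lemma~\ref{t:le} applies in $B(x)$ to the set $A(x)$.
It also applies to the set $A'$ in the definition of $g_x^{A_{t,a}}$,
for every level $a$ separating $x$ from $\sigma x$. Indeed $A'$
contains all the predecessors of one of these two sites and no
successor of the other. Using also \eqref{bp}, we see that
$\mu[\eta_x|\eta_{A(x)}]$ and $\mf p$ are close to $u_{B(x)}$, and
$\mf b$ is close to $\chi(u_{B(x)})$, with an error in $L^1(\mu)$ at
most $C\ell^{-1/4}+C_\ell\sqrt{D_{B(x)}}$. Up to the same error, the
lemma gives that $\rho(x)$ and $\rho(\sigma x)$ equal $\mu(u_{B(x)})$,
and that $j(x)$ equals $\mu(\chi(u_{B(x)}))$.

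By \eqref{dir}, \eqref{cont} and \eqref{back},
$\langle D_{B(x)}\rangle\le C_\ell\kappa_U$. The fields $\rho,j,s,q$
are bounded, and $h$, $g$ and $\mf b\,h'(\mf p)$ are uniformly
continuous. Jensen's inequality then gives
\[
 \big\langle|\rho-U|+|j-\chi(U)|+|s-h(U)|+|q-g(U)|\big\rangle
 \le\varpi(\epsilon_U),
\]
where $\epsilon_U:=\ell^{-1/4}+C_\ell\sqrt{\kappa_U}+d_U$. By the
definition of $d_U$, the averages $\langle|\ms MU-U|\rangle$ and
$\langle|\sigma\ms M^*h(U)-h(U)|\rangle$ are also at most
$\varpi(\epsilon_U)$. The operators $\ms M,\ms M^*,\sigma,\ms L$ have
norm at most $4$ in $\ell^1$ and in $\ell^\infty$. So the average in
\eqref{inter} is within $\varpi(\epsilon_U)$ of
\[
 \big\langle g(U)\,\ms LU-\chi(U)\,\ms Lh(U)\big\rangle
 =\big\langle\Gamma(U,U\circ\sigma^n)\big\rangle,
\]
where
\begin{equation}\label{comm}
 \Gamma(a,b):=(a-b)\big(g(a)-g(b)\big)
 -\big(\chi(a)-\chi(b)\big)\big(h(a)-h(b)\big).
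\end{equation}

\smallskip\noindent
\emph{Step 4. Conclusion.}
By Lemma~\ref{t:a2}, $\Gamma(a,b)\le-\frac23(a-b)^4$. Average over $U$
and use \eqref{dU}, \eqref{kU}, \eqref{inter} and $n\kappa\to0$. We get
\[
 \varlimsup_{N\to\infty}E_P\big\langle(U-U\circ\sigma^n)^4\big\rangle
 \le\varpi(\ell^{-1/4}+\sqrt\delta).
\]
By \eqref{dU} and the Cauchy--Schwarz inequality, a bound of the same
form holds for $E_P\langle(u-u\circ\sigma^n)^2\rangle$. Since
$\sigma^nx-x=\sigma^n0+O(1)$, by \eqref{lip} and \eqref{blocks} this
expectation equals $2\Delta(\sigma^n0)+O(1/\ell)+o(1)$. We conclude by
letting $\ell\to\infty$ and $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{t:speed}}\label{s:speed}

\subsection{Upper bound}

We recall the transference theorem of the geometry of numbers
\cite{Ba}: for a lattice in a $d$--dimensional Euclidean space, the
product of its covering radius and of the length of the shortest
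nonzero vector of the dual lattice is bounded by a constant depending
only on $d$.

\begin{lemma}\label{t:cover}
Every point of $\Lambda$ has a representative $y\in\bb Z^d$ such that
$|y|\le C/\gamma_N$ and $\dist(y,\bb Rv)\le C/\sqrt{\gamma_N}$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_N\le1$, and let $y'$, $y''$ be the components of
$y$ parallel and orthogonal to $v$. Consider the Euclidean norm
$\|y\|^2:=\gamma^2|y'|^2+\gamma|y''|^2$, whose dual norm is
$\|k\|_*^2=\gamma^{-2}|k'|^2+\gamma^{-1}|k''|^2$. The dual lattice of
$N\bb Z^d$ is $N^{-1}\bb Z^d$. By \eqref{gamma}, its nonzero elements
satisfy
\[
 \gamma\le|k|^2+|k\cdot v|\le\gamma\big(\|k\|_*^2+|v|\,\|k\|_*\big).
\]
Thus $\|k\|_*\ge c$, and the covering radius of $N\bb Z^d$ is at most
$C$.
\end{proof}

Suppose that \eqref{ub} fails. Then there are $N\to\infty$ and
$T=T_N\ge1$ for which the law
$P:=\bb P_\pi(\,\cdot\,|J_T\cdot v\le\theta|v|^2)$ satisfies
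\[
 \mc H(P)\le\Ent(P|\bb P_\pi)=o\big(N^d(1+\gamma_NT)\big).
\]
This law is translation invariant, and $\mc H(P)=o(N^dT)$. We claim
that, along a subsequence, $\bar\mu(\eta_0\eta_z)\to m^2$ for every
$z\ne0$. Then \eqref{cur} gives $E_P[J_T]\to\chi(m)v$, which
contradicts $J_T\cdot v\le\theta|v|^2$. Passing to a subsequence, we
are in one of two cases.

If $\gamma_NT$ is bounded, then $\Ent(\bar\mu|\pi)=o(N^d)$. Under
$\pi$, the probability that $N^{-d}\sum_x\eta_x\eta_{x+z}$ differs from
$m^2$ by a fixed amount is exponentially small in $N^d$. The claim
follows from the entropy inequality.

If $\gamma_NT\to\infty$, then $P$ has cost
$\kappa:=\max\{1/T,\,\mc H(P)/(N^dT)\}=o(\gamma_N)$. We show that
$\sup_y|\Delta(y)|\to0$ along a subsequence. If $N^2\kappa\to0$ along a
subsequence, this follows from \eqref{lip}. Otherwise we multiply
$\kappa$ by a constant so that $\kappa\ge N^{-2}$. The representatives
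given by Lemma~\ref{t:cover} satisfy
$\kappa|y|+\sqrt\kappa\dist(y,\bb Rv)\le C\sqrt{\kappa/\gamma_N}\to0$,
and we apply Proposition~\ref{t:drift} to a point maximizing
$|\Delta|$. Finally, the number of particles is fixed, so that
\[
 N^{-d}\sum_{y\ne0}\bar\mu(\eta_0\eta_y)=K_N(K_N-1)N^{-2d}\to m^2 .
\]
As the terms of this sum are asymptotically equal, the claim follows.
\qed

\subsection{Lower bound}

For $\mu>0$, finite dimensional convex duality in \eqref{I} gives the
Donsker--Varadhan formula
\[
 \min_{\div Q=0}I(\mu,Q)=\sup_\Psi\sum_{x,y,\eta}Q^\mu_{xy}(\eta)
 \big(1-e^{\nabla_{xy}\Psi(\eta)}\big).
\]
We replace $\Psi$ by $\Psi+\frac12\log\mu$, and we now choose in
\eqref{omega} the weights
$a_{xy}(\eta):=\sqrt{\mu(\eta)\mu(\eta^{xy})}$. Using again
$\sum_{x,y}p(y-x)(\eta_x-\eta_y)=0$, we obtain
\begin{equation}\label{DV}
 \min_{\div Q=0}I(\mu,Q)=\mc D(\mu)+\sup_\Psi
 \Big\{-\sum_{x,y}p(y-x)\,\omega_\Psi(x,y)-\mc R(\Psi)\Big\},
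\end{equation}
where $\mc D(\mu):=\frac14\sum_{x,y}p(y-x)D_{xy}(\mu)$ and
\[
 \mc R(\Psi):=\sum_{x,y,\eta}p(y-x)\,a_{xy}\,\iota_{xy}
 \big(e^{\nabla_{xy}\Psi}-1-\nabla_{xy}\Psi\big).
\]

\begin{proposition}\label{t:bands}
There is $C$ such that, for every $M\ge1$ and all $N$ large enough, we
can find $(\mu,Q)$ with $\div Q=0$, $I(\mu,Q)\le CMN^d\gamma_N$ and
$\|Q\|\le CN^d/M$.
\end{proposition}

\begin{proof}
If $d=1$ then $N\gamma_N\ge|v|$. We take $Q=0$, and $\mu$ concentrated
on a configuration whose particles are consecutive.

Let $d\ge2$, and let $k$ be a minimizer in \eqref{gamma}. By
Dirichlet's theorem $N\gamma_N\to0$, see \eqref{dirichlet} below.
Therefore
\[
 b:=\frac{M|k|}N+\frac{|k\cdot v|}{|k|}\le M\sqrt{\gamma_N}+N\gamma_N\to0 .
\]
Let $v'$ be the projection of $v$ on the hyperplane orthogonal to $k$,
so that $|v-v'|\le b$.

\smallskip\noindent
\emph{The measure.}
The function $R(\xi):=\dist(k\cdot\xi,N\bb Z)/|k|$ is $1$--Lipschitz
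and invariant under the translations by $v'$ and by $N\bb Z^d$. It is
uniformly distributed on $[0,N/(2|k|)]$ when $\xi$ is uniform on
$[0,N)^d$. Choose $r_1\in[2\sqrt d,4\sqrt d]$ such that $N/(2|k|)$ is
an integer multiple of $r_1$, and set
\[
 V(\xi):=b\,r_1\lfloor R(\xi)/r_1\rfloor,\qquad
 \mu(\eta):=\frac1Z\exp\Big\{-\sum_xV(x)\eta_x\Big\},\quad\eta\in\Omega .
\]
Almost every $\xi$ lies in a slab of thickness $r_1$ on which $V$ is
constant, and near $\xi$ this slab contains a ball of radius
$\sqrt d$. So there is a map $\Pi$ as in Lemma~\ref{t:route} with
$V(\Pi\xi)=V(\xi)$ almost everywhere. Note that an exchange at bounded
distance changes $\mu$ by a factor $1+O(b)$.

\smallskip\noindent
\emph{The cost.}
Let $\mc N:=\sum_{|x-y|\le r}\mu(\eta_x\ne\eta_y)$, with $r$ large
enough. We claim that
\begin{equation}\label{costN}
 \min_{\div Q=0}I(\mu,Q)\le Cb^2\mc N .
\end{equation}
Clearly $\mc D(\mu)\le Cb^2\mc N$. If $V(x)=V(y)$, then $\mu$ is
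invariant under the exchange of $x$ and $y$, and
$\omega_\Psi(x,y)=\mu(\Psi\eta_y)-\mu(\Psi\eta_x)$. Therefore the
integral of $\omega_\Psi(\Pi\xi,\Pi(\xi+v'))$ over $[0,N)^d$ vanishes.
By Lemma~\ref{t:route}, \eqref{curl} and $|v-v'|\le b$,
\begin{equation}\label{lin}
 \Big|\sum_{x,y}p(y-x)\omega_\Psi(x,y)\Big|
 \le Cb\sum_{|x-y|\le r}\mu\big(|\nabla_{xy}\Psi|\big).
\end{equation}
Let $\psi(s):=\min\{s^2,|s|\}$, so that $e^s-1-s\ge c\psi(s)$ and
$\psi(s+s')\le C(\psi(s)+\psi(s'))$. By (A1), each exchange with
$|x-y|\le r$ is a product of boundedly many exchanges along bonds of
positive rate. Hence
$\sum_{|x-y|\le r}\mu(\psi(\nabla_{xy}\Psi))\le C\mc R(\Psi)$. For
$b\le\epsilon$ we have
$b|s|\le\epsilon\psi(s)+\epsilon^{-1}b^2\id_{s\ne0}$. With $\epsilon$ a
small constant, the right hand side of \eqref{lin} is thus at most
$\mc R(\Psi)+Cb^2\mc N$. Now \eqref{costN} follows from \eqref{DV}.

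\smallskip\noindent
\emph{The number of interfaces.}
Let $\eta^*\in\Omega$ maximize $\mu$. Choose $V_*$ such that $V\le V_*$
on the occupied sites of $\eta^*$ and $V\ge V_*$ on the empty ones.
Then $\mu\le e^{-\mc E}$, where
$\mc E(\eta):=\sum_x|V(x)-V_*|\,\id_{\eta_x\ne\eta^*_x}$. Therefore
\[
 e^{\mu(\mc E)/2}\le\sum_{\eta\in\{0,1\}^\Lambda}e^{-\mc E(\eta)/2}\le e^W,
 \qquad W:=\sum_xe^{-|V(x)-V_*|/2}.
\]
Suppose that $\eta_x\ne\eta_y$, $|x-y|\le r$ and $|V(x)-V_*|>2$. Then
$\eta^*_x=\eta^*_y$, so one of the two sites contributes at least $1$
to $\mc E$. Hence $\mc N\le C(W+\mu(\mc E))\le CW$.

The unit cubes around the sites at which $V$ lies in a given unit
interval are contained in a set on which $R$ lies in an interval of
length $C/b$. So there are at most $CN^d|k|/(Nb)$ such sites, and
\[
 \mc N\le CW\le CN^d\frac{|k|}{Nb}\le\frac{CN^d}M .
\]
For the minimizer $Q$ in \eqref{costN} we get
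$I(\mu,Q)\le CN^db|k|/N\le CMN^d\gamma_N$. Finally
$\|Q^\mu\|\le C\mc N$, and by \eqref{l1} $\|Q\|\le CN^d/M$ for large
$N$.
\end{proof}

We can now prove \eqref{lb}. Let $P$ be the law of the chain with rates
$Q/\mu$ started from $\mu$, which is stationary because $\div Q=0$. We
have $E_P|J_T|\le C\|Q\|/N^d\le C/M$. For $M$ a large constant,
Markov's inequality shows that the event
$\mc B:=\{J_T\cdot v\le\theta|v|^2\}$ satisfies $P(\mc B)\ge1/2$.
Moreover
\[
 \Ent(P|\bb P_\pi)=\Ent(\mu|\pi)+T\,I(\mu,Q)\le CN^d(1+M\gamma_NT).
\]
We conclude by the entropy inequality
$-P(\mc B)\log\bb P_\pi(\mc B)\le\Ent(P|\bb P_\pi)+\log2$.
\qed

\section{Proof of Theorem \ref{t:axis}}\label{s:axis}

\subsection{Lower bound on the cost}

Consider a subsequence along which $N^{2-d}\mc I_N(\theta)$ has a
finite limit, and let $(\mu,Q)$ be a minimizer in \eqref{IN}. By
convexity we can take it translation invariant. The stationary chain
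with rates $Q/\mu$ on $[0,N^2]$ has cost $\kappa=C/N^2$, with $C\ge1$,
and $\bar\mu=\mu$.

Let $\rho^N(\xi):=\eta_{\lfloor N\xi\rfloor}$, regarded as an element
of the weakly compact set of the profiles $\bb T^d\to[0,1]$. Along a
further subsequence it converges in law to a random profile $\rho$ with
$\int\rho=m$. We denote by $E$ the expectation with respect to $\rho$.

Apply \eqref{blocks} to cubes of side $\epsilon N$, and let
$N\to\infty$ and then $\epsilon\to0$. The first identity gives
$\mu(\eta_0\eta_{e_1})\to E\int\rho^2$. By \eqref{cur} and \eqref{lip},
$J(Q)\to v\,E\int\chi(\rho)$, so that
\begin{equation}\label{constraint}
 E\int\chi(\rho)\le\theta .
\end{equation}
By Proposition~\ref{t:drift}, $\Delta(\lfloor sN\rfloor e_1)\to0$ for
every $s\in[0,1]$. The second identity in \eqref{blocks} then gives
$E\int(\rho(\cdot+se_1)-\rho)^2=0$. Hence $\partial_1\rho=0$ almost
surely.

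We next show that $\varliminf N^{2-d}I(\mu,Q)\ge E\,\mc W(\rho)$. This
is the usual energy estimate, cf.\ \cite{KL,BGL}. Taking $\Psi=0$ in
\eqref{DV}, and approximating $\mu$ by positive measures, we get
$I(\mu,Q)\ge\mc D(\mu)$. Let
$G(\xi,\rho)=\sum_{i\le n}\zeta_i(\rho)G_i(\xi)$, where the $G_i$ are
smooth vector fields and the $\zeta_i$ are smooth functions of finitely
many Fourier coefficients of $\rho$. We use
\[
 (\sqrt\alpha-\sqrt{\alpha'})^2\ge2f(\alpha-\alpha')-2f^2(\alpha+\alpha')
\]
on $\{\iota_{x,x+z}=1\}$, with $\alpha=\mu(\eta)$,
$\alpha'=\mu(\eta^{x,x+z})$ and $f=z\cdot G(x/N,\rho^N)/(2N)$. An
exchange changes $f$ by $O(N^{-d-2})$. Therefore
\begin{multline*}
 N^{2-d}\mc D(\mu)\ge\frac1{2N^d}\sum_{x,z}p(z)\,
 \mu\Big(N\,z\cdot G(x/N,\rho^N)\,(\eta_x-\eta_{x+z})\\
 -\tfrac12\big(z\cdot G(x/N,\rho^N)\big)^2(\eta_x-\eta_{x+z})^2\Big)-o(1).
\end{multline*}
After a summation by parts, the first term converges to
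$E\int\rho\div(\ms SG)$.

For the second term, let $B$ be a cube of side $\epsilon N$. By
Lemma~\ref{t:iso}, the expectations of all the products of four
distinct variables in or near $B$ agree up to $O(\epsilon)$. So the
mean square difference between $|B|^{-1}\sum_{x\in B}\eta_x\eta_{x+z}$
and $u_B^2$ is $O(\epsilon)+o(1)$. It follows that the second term
converges to $-E\int\chi(\rho)\,G\cdot\ms SG$.

Now let $\zeta_i$ approximate, boundedly and in probability, the
indicator of the event that $G_i$ is the first maximizer among
$G_1,\dots,G_n$ in the definition of $\mc W(\rho)$. Let $(G_i)$ run
through a dense sequence starting from $0$. The energy estimate follows
by monotone convergence.

Since $\mc W(\rho)<+\infty$ almost surely, $\rho$ is not an indicator
function and $\int\chi(\rho)>0$. By \eqref{F},
$\mc W(\rho)\ge\mc I(\int\chi(\rho))$. The function $\mc I$ is convex
and nonincreasing, so Jensen's inequality and \eqref{constraint} give
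$\varliminf N^{2-d}\mc I_N(\theta)\ge\mc I(\theta)$.

\subsection{Upper bound on the cost}

Let $\rho\colon\bb T^d\to(0,1)$ be smooth with $\partial_1\rho=0$,
$\int\rho=m$ and $\int\chi(\rho)<\theta$. Consider the product measure
with densities $\rho(x/N)+c_N$, where $c_N\to0$ is chosen so that the
mean number of particles is $K_N$. Let $\mu$ be this measure
conditioned on $\Omega$. By the local limit theorem, the conditioning
event has probability at least $cN^{-d/2}$. By Hoeffding's inequality,
spatial averages of local functions with continuous weights thus have
the same limits under $\mu$ as under the product measure. Set
\[
 Q_{xy}(\eta):=p(y-x)\,\iota_{xy}(\eta)\sqrt{\mu(\eta)\mu(\eta^{xy})}.
\]
By Condition~\ref{c:axis}, the part of $Q$ with $y-x\notin\bb Ze_1$ is
symmetric. The remaining part agrees with $Q^\mu$, and it is divergence
free because $\mu$ is exchangeable on each line parallel to $e_1$.
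Hence $\div Q=0$. From
$\Phi(\sqrt{\alpha\alpha'},\alpha)+\Phi(\sqrt{\alpha\alpha'},\alpha')
=(\sqrt\alpha-\sqrt{\alpha'})^2$ we get $I(\mu,Q)=\mc D(\mu)$.

On $\{\iota_{x,x+z}=1\}$ we have
$\mu(\eta^{x,x+z})/\mu(\eta)
=1+N^{-1}\big[(z\cdot\nabla\rho/\chi(\rho))(x/N)+o(1)\big]$. Therefore
\[
 N^{2-d}I(\mu,Q)\to\mc W(\rho),\qquad J(Q)\to v\int\chi(\rho),
\]
and $\bar{\mc I}(\theta):=\varlimsup_NN^{2-d}\mc I_N(\theta)\le\mc W(\rho)$.

Any profile in \eqref{F} can be approximated in $L^2$ by smooth ones
with values in $(0,1)$, by mollifying it and mixing it with the
constant $m$. By convexity these operations do not increase $\mc W$.
Thus $\bar{\mc I}(\theta)\le\mc F(\theta')$ whenever
$0<\theta'<\theta$. The function $\bar{\mc I}$ is convex and finite on
$(0,\infty)$, hence continuous. We deduce $\bar{\mc I}\le\mc F$, and
therefore $\bar{\mc I}\le\mc I$.
\qed

\section{Arithmetic of the drift}\label{s:ex}

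\begin{proof}[Proof of Corollary~\ref{t:exp}]
By Dirichlet's theorem \cite{Sc}, for each $q\ge1$ there is
$k\in\bb Z^d\setminus\{0\}$ with $|k|\le Cq$ and
$|k\cdot v|\le Cq^{1-d}$. Choosing $q=N^{1/(d+1)}$ we get
\begin{equation}\label{dirichlet}
 N^{-2}\le\gamma_N\le CN^{-2d/(d+1)},
\end{equation}
which proves (i). In case (ii), the given $k$ shows that
$\gamma_N\le CN^{-2}$.

Assume now that $|k\cdot v|\ge c|k|^{1-d-\epsilon}$ for all $k\ne0$.
Distinguishing whether $|k|$ is larger or smaller than
$N^{1/(d+1+\epsilon)}$, we find $\gamma_N\ge cN^{-2+2/(d+1+\epsilon)}$.
With $\epsilon=0$ this is (iii). By the Borel--Cantelli lemma, for
almost every $v$ the assumption holds for every $\epsilon>0$, and (iv)
follows.
\end{proof}

\emph{Planar examples}. Let $d=2$, and let the particles jump to the
right at rate $1$ and upwards at rate $\alpha>0$, so that
$v=(1,\alpha)$. If $\alpha$ is rational, then
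$\mc I_N(\theta)\asymp1$, as on a ring. If $\alpha$ is a quadratic
irrational, then $\mc I_N(\theta)\asymp N^{2/3}$. In this case the
construction of Proposition~\ref{t:bands} has order $N^{1/3}$ bands,
each of width of order $N^{2/3}$.

\smallskip
\emph{Absence of a power law}. In the same model, let $\alpha$ be any
irrational number and let $q$ be the denominator of one of its
convergents. Then $|k\cdot v|\ge1/(2q)$ whenever $0<|k|<q$, so for
$N=q^3$ we have $\gamma_N\ge N^{-4/3}/2$. If $\alpha$ is a Liouville
number, for every $n$ there are arbitrarily large $k$ with
$|k\cdot v|\le|k|^{-n}$. For $N=\lceil|k|^{n}\rceil$ we then have
$\gamma_N\le CN^{-2+2/n}$. For such drifts
\[
 \varliminf_{N\to\infty}\frac{\log\mc I_N(\theta)}{\log N}=0,\qquad
 \varlimsup_{N\to\infty}\frac{\log\mc I_N(\theta)}{\log N}=\frac23 .
\]

\appendix
\section{Two elementary inequalities}

\begin{lemma}\label{t:a1}
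Let $(\alpha_i)$ and $(\alpha'_i)$ be finite families of positive
numbers with sums $\alpha$ and $\alpha'$. Set
$\bar a:=\sum_i\alpha_i\wedge\alpha_i'$ and
$D:=\sum_i(\sqrt{\alpha_i}-\sqrt{\alpha'_i})^2$. Then
\[
 \Big|\bar a\log\frac{\alpha'}\alpha-(\alpha'-\alpha)\Big|\le CD .
\]
\end{lemma}

\begin{proof}
By symmetry we can assume $\alpha\le\alpha'$. The Cauchy--Schwarz
inequality gives $(\sqrt{\alpha'}-\sqrt\alpha)^2\le D$. It also shows
that $\alpha-\bar a$ and $\alpha'-\alpha$ are at most
$\sum_i|\alpha_i-\alpha'_i|\le2\sqrt{D\alpha'}$.

If $\alpha'\ge4\alpha$, both terms in the statement lie in
$[0,\alpha']$, and $\alpha'\le4D$. Otherwise
$0\le\log(\alpha'/\alpha)\le C\sqrt{D/\alpha}$, so replacing $\bar a$
by $\alpha$ gives an error at most $CD$. Finally
$|\alpha\log(\alpha'/\alpha)-(\alpha'-\alpha)|
\le(\alpha'-\alpha)^2/\alpha\le CD$.
\end{proof}

\begin{lemma}\label{t:a2}
The function \eqref{comm} satisfies $\Gamma(a,b)\le-\frac23(a-b)^4$ on
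$[0,1]^2$.
\end{lemma}

\begin{proof}
By continuity and symmetry we can assume $0<a<b<1$. Since
$h''=1/\chi\ge4$, we have $g'=\chi'h'$. As $\chi''=-2$,
\begin{align*}
 \Gamma(a,b)&=\frac12\int_a^b\!\!\int_a^b
 \big(\chi'(s)-\chi'(s')\big)\big(h'(s)-h'(s')\big)\,ds\,ds'\\
 &\le-4\int_a^b\!\!\int_a^b(s-s')^2\,ds\,ds'=-\frac23(b-a)^4 .\qedhere
\end{align*}
\end{proof}

\end{document}
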